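\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pfstep}[1]{\smallskip\noindent{\it #1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\ls}{\lesssim}
\newcommand{\rd}{\partial}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Stability of vacuum for the Landau--Coulomb equation\\ in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Landau equation with the Coulomb potential for $x\in\R^2$ and $v\in\R^3$. We show that every non-negative Schwartz datum which is small in a weighted $C^M$ norm gives a global smooth solution. No lower bound, analyticity or other structure is assumed, and compactly supported data are allowed.

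These solutions do not scatter to free transport. Around each free trajectory they spread into a Gaussian of width of order $\sqrt{t\log t}$, whose height $(4\pi t\log t)^{-1}$ does not depend on the data.

The proof rests on a large logarithm in the diffusion coefficient, which is created by the anisotropy of the dispersion. It is combined with a maximum principle and with energy estimates in $L^p$ for $p$ close to $1$.
\end{abstract}

\section{Introduction}

Let $f(t,x,v)\geq0$ be a particle density, with $t\geq0$, $x\in\R^2$ and $v=(v',v_3)\in\R^2\times\R$. We study the Landau equation with the Coulomb potential,
\begin{equation}\label{Landau}
\rd_tf+v'\cdot\nabla_xf=Q(f,f),\qquad f(0,x,v)=f_{\rm in}(x,v),
\end{equation}
where
\[
Q(f,f)=\nabla_v\cdot\int_{\R^3}a(v-v_*)\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\ud v_*,\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\]
Since $\rd_i\rd_ja_{ij}=-8\pi\delta_0$, we also have $Q(f,f)=(a*f):\nabla_v^2f+8\pi f^2$. Solutions of \eqref{Landau} are the solutions of the three-dimensional equation which do not depend on $x_3$. They describe the expansion of a column of plasma.

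Luk \cite{Luk} proved that the vacuum $f\equiv0$ is stable on $\R^3$ when the factor $|z|^{-1}$ in $a$ is replaced by $|z|^{\gamma+2}$ with $\gamma\in(-2,0)$. In that range the collision term is integrable in time along free transport. In the physical case $\gamma=-3$ it does not decay along free transport at all, in any space dimension. Global solutions near vacuum on $\R^3$ are known for $\gamma=-3$ only for a special class of positive analytic data \cite{Li}. Our main result covers a whole neighborhood of vacuum, in two space dimensions.

\begin{theorem}\label{thm:main}
There are $M\in\mathbb N$ and $\epsilon_0,C>0$ with the following property. Let $f_{\rm in}\geq0$ be a Schwartz function on $\R^2\times\R^3$ with
\[
\epsilon:=\sum_{|\alpha|\leq M}\|(1+|x|+|v|)^M\rd_{x,v}^\alpha f_{\rm in}\|_{L^\infty}\leq\epsilon_0.
\]
Then \eqref{Landau} has a unique non-negative solution $f\in C^\infty([0,\infty);\mathcal S(\R^2\times\R^3))$. It satisfies
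\begin{equation}\label{main.bound}
\|f(t)\|_{L^\infty}\leq C\min\Big\{\epsilon,\frac1{(2+t)\log(2+t)}\Big\},\qquad \int f(t,x,v)\ud v\leq\frac C{(1+t)^2}.
\end{equation}
\end{theorem}

\begin{remark}[The space dimension]
We do not settle the corresponding problem for $x\in\R^3$, which remains open for general small data. The mechanism behind Theorem~\ref{thm:main} needs a direction in which there is no dispersion; see Section~\ref{sec:method}.
\end{remark}

Mass is conserved, and \eqref{main.bound} shows that $f(t,x+tv',v)\to0$ uniformly. Hence none of the non-zero solutions in Theorem~\ref{thm:main} approaches a solution of the free transport equation in $L^1$. The next theorem gives their actual behavior.

\begin{theorem}\label{thm:asymptotics}
Let $f$ be as in Theorem~\ref{thm:main}. There is a non-negative $N_\infty\in C^2(\R^3)$ with $\int N_\infty\ud v=\iint f_{\rm in}\ud x\ud v$ such that
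\begin{equation}\label{profile}
\lim_{t\to\infty}\ t\log t\ f\big(t,\,tv'+\sqrt{t\log t}\,\xi,\,v\big)=\frac1{4\pi}\exp\Big(-\frac{|\xi|^2}{4N_\infty(v)}\Big).
\end{equation}
The convergence is locally uniform on $\R^2\times\{N_\infty>0\}$. It also holds in $L^1(\R^2_\xi\times\R^3_v)$, with the limit defined as $0$ where $N_\infty=0$.
\end{theorem}

In particular the rate in \eqref{main.bound} is sharp for every non-zero solution. For the macroscopic quantities, the theorem implies that the temperature along the column freezes, while the transverse temperature decays like $t^{-1}\log t$. Under free transport the latter would decay like $t^{-2}$.

\begin{corollary}\label{cor:macro}
For every $y\in\R^2$ and $j=0,1,2$, as $t\to\infty$,
\[
t^2\int v_3^jf(t,ty,v)\ud v\to\int_\R u^jN_\infty(y,u)\ud u,\qquad
\frac{t^3}{\log t}\int|v'-y|^2f(t,ty,v)\ud v\to4\int_\R N_\infty(y,u)^2\ud u .
\]
\end{corollary}

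\subsection{Method of proof}\label{sec:method}

\subsubsection{The large logarithm}
Write $f=g(t,y,w,u)$ with $y=x/t$, $w=tv'-x$ and $u=v_3$. At a late time the particles at $x$ have $v'$ close to $y$, but their $v_3$ is still spread out. The velocity distribution is therefore a thin needle, and the Coulomb potential of a needle is logarithmically large on its axis. To leading order one finds
\[
\rd_tg=N\log t\,\Delta_wg+8\pi g^2,\qquad N(t,y,u)=\int g\ud w,
\]
with $N$ almost conserved. The diffusion gives $g\ls(t\log t)^{-1}$, whatever the size of $N$ and the shape of $g$. The reaction term is then weaker than the diffusion by a factor $\log t$.

\subsubsection{Degenerate data}
A ball around vacuum contains data for which $N$ vanishes, and data whose profile in $w$ has many scales. Collisions set in at the time $1/N$, up to a logarithm, so both the collisionless and the diffusive regime are present at all times. We measure $g$ in $L^1_w$. In this norm the key bound $\|\nabla_w^2g\|_{L^1_w}\ls(t\log t)^{-1}$ holds uniformly across the regimes. In place of a lower bound we use Glaeser's inequality $|\nabla N|^2\ls N\sup|\nabla^2N|$.

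\subsubsection{Energy estimates close to $L^1$}
The approximation above loses derivatives, so we need a bound at a high order $n$. It may grow like $t^A$, but $A$ must not depend on $n$. We work in $L^p$ with $p=1+1/\log T$ up to the time $T$. This norm is close enough to $L^1$ for the sharp bound above to apply, and it still has a dissipation term. Every commutator whose constant depends on $n$ gains either a power of $t$ or a power of $\log t$.

\subsubsection{Descent}
The growth $t^A$ is far too large at low order. There we use that the logarithmically large part of the diffusion coefficient depends on $g$ only through $N$. Since $N$ is almost conserved together with two derivatives, this part causes no growth.

\subsection{Related works}
The stability of vacuum for the cutoff Boltzmann equation goes back to Illner and Shinbrot \cite{IS}, and a scattering theory is developed in \cite{BGGL}. For long-range interactions the first result is \cite{Luk}. It was extended by Chaturvedi to hard potentials \cite{Ch1} and to the non-cutoff Boltzmann equation \cite{Ch2}. In all these works the solution approaches free transport. From \cite{Luk} we take the plan of combining a maximum principle, commuted energy estimates and a descent in the number of derivatives.

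For the Coulomb potential, global solutions are known near Maxwellians \cite{Guo} and in the spatially homogeneous case \cite{GS}. Local existence and continuation criteria are in \cite{HST,GH}. Chaturvedi and Luk \cite{CL} proved the linear stability of traveling Maxwellians. The closest work is that of Li \cite{Li}, who treats $\gamma\in[-3,-2]$ on $\R^3$. The data there have the form $\epsilon\rho_0(v)F_0(x,v)$, where $\rho_0$ is positive, analytic and polynomially decaying, and $F_0$ is a perturbed Gaussian in $x$. Those solutions become locally Maxwellian. We use the same variables $x/t$ and $x-tv$ as \cite{Li}, but the dynamics and the estimates are different.

If the dependence on $y$ is dropped, our equation for $g$ describes a homoenergetic flow with cylindrical dilatation. Such flows are studied formally for the Boltzmann equation in \cite{JNV}, and their global existence for the Landau equation is proved in \cite{CGN}. The freezing of one temperature, with slow decay of the other, is familiar from the formal theory of steady source flows \cite{EC,HW}.

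\subsection{Outline of the paper}
\textbf{Section~\ref{sec:notation}} fixes the notation and \textbf{Section~\ref{sec:local}} contains the local theory. The bootstrap argument is set up in \textbf{Section~\ref{sec:bootstrap}}, and the coefficients are estimated in \textbf{Section~\ref{sec:coeff}}. We then improve the bootstrap assumptions by a maximum principle (\textbf{Section~\ref{sec:MP}}), by $L^1_w$ estimates (\textbf{Section~\ref{sec:slice}}) and by energy estimates (\textbf{Section~\ref{sec:EE}}). Theorem~\ref{thm:main} is proved in \textbf{Section~\ref{sec:everything}}, and the asymptotic results in \textbf{Section~\ref{sec:long}}.

\section{Notations and elementary inequalities}\label{sec:notation}

\textbf{Variables.} We shift the initial time to a large number $t_*$. For $t\geq t_*$, $y,w\in\R^2$ and $u\in\R$, put
\[
g(t,y,w,u)=f\big(t-t_*,\,ty,\,(y+w/t,u)\big),\qquad L=\log t,\qquad \D=(\rd_{w_1},\rd_{w_2},t^{-1}\rd_u).
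\]
This change of variables preserves Lebesgue measure. With $z=(z',z_3)=((w-w_*)/t,\,u-u_*)$, define
\[
B[h]=\iint a(z)\,h(y,w_*,u_*)\ud w_*\ud u_*,\qquad \K h=\iint\frac{|h(y,w_*,u_*)|}{|z|}\ud w_*\ud u_* .
\]
The operator $B[\cdot]$ commutes with derivatives in $(y,w,u)$, and $|B[h]|\ls\K h$. We write $B=B[g]\geq0$, and $B'$ for its upper left $2\times2$ block. Equation \eqref{Landau} becomes
\begin{equation}\label{eq:g}
\rd_tg+t^{-2}w\cdot\nabla_yg=B:\D^2g+8\pi g^2,\qquad\text{and}\qquad \D_i\D_jB_{ij}=-8\pi g .
\end{equation}

\textbf{Slices.} A \emph{slice} is a plane on which $\zeta=(y,u)$ is constant. We write $Z=\nabla_\zeta$. The norm $\|h\|_q=\|h\|_{L^q(\R^2_w)}$ is taken on a slice, so it is a function of $(t,\zeta)$, and $[h]=\sup_\zeta\|h\|_1$. The norm $\|h\|_{L^p}$ is taken in all of $(y,w,u)$. The $P_\lambda$, $\lambda\in2^{\mathbb Z}$, are Littlewood--Paley projections in $w$. As usual $\jb\cdot=(1+|\cdot|^2)^{1/2}$.

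\textbf{Parameters.} We fix
\[
\sigma=10^{-4},\qquad\delta=100\sigma,\qquad\mu=t^{\frac12+\sigma},\qquad\Gamma=(\mu^{-1}Z,\nabla_w).
\]
Thus $\Gamma$ is the gradient in the variables $(\mu\zeta,w)$, and \emph{cubes} are always taken in these variables. The other parameters are chosen in this order: a small $\kappa\ll\sigma$, an absolute constant $A$, an integer $n\gg A/\kappa$, an integer $m\gg n^2/\kappa$, a large $t_*$, and finally $M$ and $\epsilon_0$.

\emph{The constants $c,C$ and those implied by $\ls$ are absolute. In particular they do not depend on $\kappa$, $A$ or $n$.} Constants $C_n$ may depend on $\kappa,n,m$. Since $t_*$ is large, any positive power of $t$ or of $L$ absorbs $C_n$.

\textbf{Standard inequalities.} On $\R^2$ we have the Sobolev and Hardy inequalities
\begin{equation}\label{Sob}
\|h\|_2\ls\|\nabla_wh\|_1,\qquad\|h\|_\infty\ls\|\nabla_w^2h\|_1,\qquad\int\frac{|h(w_*)|}{|w-w_*|}\ud w_*\leq\|\nabla_wh\|_1 .
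\end{equation}
For $0\leq j\leq i$ and $\eta>0$ we have the interpolation inequality
\begin{equation}\label{interp}
\|\Gamma^jh\|\leq C_i\big(\eta^{-j}\|h\|+\eta^{i-j}\|\Gamma^ih\|\big).
\end{equation}
Here $\|\cdot\|$ is any $L^q$ norm on a cube of side $\eta$, or the supremum of $\|\cdot\|_1$ over a cube of side $\eta$ in $\mu\zeta$. The same holds on a single slice, or on a square of side $\eta$ in it, with $\nabla_w$ in place of $\Gamma$.

The next lemma contains the inequalities of Glaeser \cite{Gl} and Ole\u\i nik \cite{OR}.

\begin{lemma}\label{lem:GO}
(i) If $h\geq0$, then $\|Zh\|_1^2\ls\|h\|_1[Z^2h]$. If $\phi(\zeta)\geq0$, then $|Z\phi|^2\ls\phi\sup|Z^2\phi|$.

(ii) Let $X(\tau)\geq0$, $|\tau|\leq\eta\leq\infty$, be a $C^2$ family of symmetric $3\times3$ matrices. For symmetric $S$,
\[
(\dot X(0):S)^2\ls\big(\sup|\ddot X|+\eta^{-2}|X(0)|\big)\operatorname{tr}(SX(0)S).
\]
\end{lemma}
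\begin{proof}
If $\phi\geq0$ is a function of one variable, Taylor's formula at $\pm\tau$ gives $\tau|\dot\phi(0)|\leq\phi(0)+\tau\int_{-\tau}^\tau|\ddot\phi|$. For (i), integrate this in $w$ if necessary and optimize in $\tau$. For (ii), diagonalize $X(0)$ and take $\phi=X(\tau)\xi\cdot\xi$ with $\xi=e_i\pm e_j$. Optimizing in $\tau\leq\eta$ gives $\dot X_{ij}(0)^2\ls(\sup|\ddot X|+\eta^{-2}|X(0)|)(X_{ii}(0)+X_{jj}(0))$. Multiply by $S_{ij}^2$ and sum.
\end{proof}

We also need Nirenberg's inequality \cite{Nir} in mixed norms, with a constant that stays bounded as $p\to1$.

\begin{lemma}\label{lem:GN}
For $F\in C_c^\infty$, $1\leq p\leq2$ and $0<j<i$,
\[
\|\Gamma^jF\|_{L^{pi/j}_\zeta L^p_w}\leq C_i\|F\|_{L^\infty_\zeta L^p_w}^{1-j/i}\|\Gamma^iF\|_{L^p}^{j/i}.
\]
The same holds with $\mu^{-1}Z$ in place of $\Gamma$.
\end{lemma}
\begin{proof}
By induction it suffices to prove $\|\rd F\|_{L^qL^p}^2\ls\|F\|_{L^{q_0}L^p}\|\rd^2F\|_{L^{q_1}L^p}$ for one coordinate derivative $\rd$, where $2/q=1/q_0+1/q_1$. For a derivative in $w$, use \eqref{interp} on each slice and H\"older's inequality. For a derivative in $\zeta$ it suffices, again by H\"older's inequality, to work on a line. On any interval $I$,
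\[
\sup_I\|\rd F\|_p\ls|I|^{-2}\int_I\|F\|_p+\int_I\|\rd^2F\|_p .
\]
Each point with $\rd F\neq0$ is the center of an interval on which the two terms are equal. On such an interval $\|\rd F\|_{L^q(I)L^p}^2\ls\|F\|_{L^{q_0}(I)L^p}\|\rd^2F\|_{L^{q_1}(I)L^p}$. Cover any compact subset of $\{\rd F\neq0\}$ by such intervals with overlap at most two, and sum using H\"older's inequality.
\end{proof}

\section{Local existence}\label{sec:local}

The local theory is standard; compare \cite{HST}. We give the version that we need. Let $\|h\|_{k,l}=\sum_{|\alpha|\leq k}\|\jb{(x,v)}^l\rd^\alpha_{x,v}h\|_{L^2}$.

\begin{proposition}\label{prop:local}
Let $f_{\rm in}\geq0$ be a Schwartz function. Then \eqref{Landau} has a unique maximal non-negative solution $f\in C^\infty([0,T_{\max});\mathcal S)$. If $T_{\max}<\infty$, then $\|f(t)\|_{20,2}$ is unbounded. Given $T$, $k\geq20$ and $l\geq2$, if $\|f_{\rm in}\|_{k,l}$ is small enough, then $T_{\max}>T$ and $\|f(t)\|_{k,l}\leq C_{k,l,T}\|f_{\rm in}\|_{k,l}$ on $[0,T]$.
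\end{proposition}
\begin{proof}
Given $f\geq0$, consider the linear equation $\rd_th+v'\cdot\nabla_xh=(a*f):\nabla_v^2h+8\pi fh$. For $k\geq20$, $l\geq2$ and $k'=\lfloor k/2\rfloor+6<k$, the weighted $L^2$ estimate reads
\[
\tfrac{\ud}{\ud t}\|h\|_{k,l}\leq C_{k,l}\big((1+\|f\|_{k',2})\|h\|_{k,l}+\|f\|_{k,2}\|h\|_{k',l}\big).
\]
Indeed, the commutators with exactly one derivative on $a*f$ are absorbed by the dissipation, by Lemma~\ref{lem:GO}(ii). For the others, use $\|a*\phi\|_{L^\infty_v}\ls\|\jb v^2\phi\|_{L^2_v}$, and Sobolev embedding for the factor with fewer derivatives. The estimate is uniform if a small multiple of $\Delta_{x,v}h$ is added. So the linear equation is solvable in $\mathcal S$. It preserves positivity and mass, and hence contracts $L^1$.

The iterates of the map $f\mapsto h$ are bounded in $\|\cdot\|_{20,2}$ for a time depending only on $\|f_{\rm in}\|_{20,2}$. By induction on $k$ they are bounded in every $\|\cdot\|_{k,l}$ for the same time. Since $\|(a*\phi):\nabla_v^2h+8\pi\phi h\|_{L^1}\leq C(h)\|\phi\|_{L^1}$, they converge in $L^1$, and the solution is unique. The last assertion follows from the estimate above with $h=f$.
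\end{proof}

\section{Bootstrap assumptions and the bootstrap theorem}\label{sec:bootstrap}

Define the kernel $J(s)=(|s|+t^{-20})^{-1}\jb{t^{-20}s}^{-1}$ on $\R$. It satisfies
\begin{equation}\label{J}
\textstyle\int J\ud s\ls L,\qquad J*J\ls LJ,\qquad0\leq\rd_tJ\ls J/t .
\end{equation}
From now on $*$ denotes convolution in $u$. Put
\[
N=\int g\ud w,\qquad\rho=\int N\ud u,\qquad\psi=(1+t^\delta\rho)^{\frac12},\qquad b=t^{-\frac32}+J*N,\qquad r=(1+tb)^{\frac12}.
\]
We shall see that $b$ is the size of the diffusion coefficient on a slice, and that $r$ is the width of $g$ there. The weight $\psi$ records that $g$ is smoother where the density is large. Let $\Xi=1+|y|+|u|+|w|/(t^{\kappa/2}r)$. The bootstrap assumptions are
\begin{align}
N&\leq\jb u^{-4},\tag{B1}\label{B1}\\
g&\leq t\,\Xi^{-m},\tag{B2}\label{B2}\\
[\nabla_w^2g]&\leq t^{-1}L^{-\frac12},\tag{B3}\label{B3}\\
[Z^2g]&\leq t^\sigma,\tag{B4}\label{B4}\\
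\psi^j|\Gamma^jg|&\leq t^A\quad\text{for }j\leq n-5.\tag{B5}\label{B5}
\end{align}
By Proposition~\ref{prop:local} we can choose $M$ and $\epsilon_0$ so that $g$ exists on $[t_*,2t_*]$ and satisfies there
\begin{equation}\label{initial}
\jb{(y,w,u)}^{30m}|\rd^\alpha_{y,w,u}g|\leq t_*^{-100n}\qquad\text{for }|\alpha|\leq n .
\end{equation}

\begin{theorem}[Bootstrap theorem]\label{thm:BA}
The parameters can be chosen so that the following holds. If $g$ is a Schwartz solution on $[t_*,T_{Boot})$, $T_{Boot}>2t_*$, which satisfies \eqref{initial} and \eqref{B1}--\eqref{B5}, then \eqref{B1}--\eqref{B5} hold with their right-hand sides halved.
\end{theorem}

The hypotheses of Theorem~\ref{thm:BA} are in force in Sections~\ref{sec:coeff}--\ref{sec:EE}.

\section{Estimates for the coefficients}\label{sec:coeff}

\subsection{Preliminary estimates}

\begin{lemma}\label{lem:N}
Let $\ell=c(t^{-\sigma}N)^{1/2}$ with $c$ small, and $\beta=t^{-\delta/2}\psi^2$. On every slice,
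\begin{gather}
\|Zg\|_1\ls(t^\sigma N)^{\frac12},\qquad N(y,u+s)\leq2N(y,u)+Ct^\sigma s^2,\label{Zg}\\
\|g(y,\cdot,u+s)-g(y,\cdot,u)\|_1\leq N/4\quad\text{for }|s|\leq\ell,\label{ell}\\
LN\ls b\ls L,\qquad|Zb|^2\ls Lt^\sigma b,\qquad|Zr|\leq\mu,\qquad r|Z^2r|\ls\mu^2,\label{b}\\
\psi\leq2t^{\delta/2},\qquad|\nabla_y\rho|\leq t^\sigma,\qquad b+t^{-1}\leq\beta.\label{psi}
\end{gather}
In particular $b$ changes by at most a factor $2$ within distance $c(b/Lt^\sigma)^{1/2}$ of $\zeta$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:GO}(i), \eqref{B4} and Taylor's formula give \eqref{Zg} and \eqref{ell}. If $N\geq t^{-2}$, then \eqref{ell} gives $b\geq\frac12N\int_{-\ell}^\ell J\gtrsim LN$. If $N<t^{-2}$ this bound is trivial. By \eqref{J} we have $b\ls L$ and $|Z^2b|\ls Lt^\sigma$, and the rest of \eqref{b} follows from Lemma~\ref{lem:GO}(i).

The first two bounds in \eqref{psi} follow from \eqref{B1} and \eqref{Zg}. By \eqref{ell}, $\rho\gtrsim N\ell$ for every $u$. Hence $\sup_uN\ls t^{\sigma/3}\rho^{2/3}\leq t^{\sigma/3-2\delta/3}\psi^2$, which gives the third.
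\end{proof}

By \eqref{psi}, $\psi^n$ changes by at most a factor $2$ when $y$ moves by $O(t^{-1/4})$. We define the \emph{core} to be
\[
\mathcal C=\{|w|\leq t^\kappa r,\ |y|+|u|\leq t^\kappa\}.
\]

\begin{lemma}\label{lem:interp}
Outside $\mathcal C$,
\begin{equation}\label{tail}
|\Gamma^jg|\leq(t\jb y\jb w\jb u)^{-3n}\qquad\text{for }j\leq n-6 .
\end{equation}
Let $\mathfrak m_0=\beta$, $\mathfrak m_1=(\beta/t)^{1/2}$ and $\mathfrak m_j=t^{-1}\psi^{2-j}$ for $j\geq2$. On every slice,
\begin{gather}
\|Z\nabla_wg\|_1\ls Lt^{(\sigma-1)/2},\qquad\|\Gamma^2g\|_1\ls\|\nabla_w^2g\|_1+t^{-1-\sigma/3},\label{mixed}\\
\|\Gamma^jg\|_1\leq t^\kappa\mathfrak m_j\quad(j\leq10),\qquad\|\Gamma^jg\|_\infty\leq1\quad(j\leq8),\label{mj}\\
\|\nabla_w^2h\|_1\leq t^{\kappa/2}\|h\|_1+t^{-10}\qquad\text{for }h=g\text{ and }h=Zg.\label{smallslice}
\end{gather}
\end{lemma}
\begin{proof}
Outside $\mathcal C$ we have $\Xi\geq t^{\kappa/2}$, and so $t\jb y\jb w\jb u\leq\Xi^{5/\kappa}$. By \eqref{b}, $\Xi$ changes by a bounded factor on unit cubes. Interpolating between \eqref{B2} and \eqref{B5} on unit cubes gives \eqref{tail}, since $m\gg n^2/\kappa$. With \eqref{B5} it follows that
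\begin{equation}\label{crude}
\|\Gamma^jg\|_1\leq t^{A+2}\psi^{-j}\qquad\text{for }j\leq n-6.
\end{equation}
By \eqref{interp}, \eqref{B3} and \eqref{B4}, we have $\lambda[P_\lambda Zg]\ls\lambda[P_\lambda g]^{1/2}[Z^2g]^{1/2}\ls t^{(\sigma-1)/2}$. Sum this over $t^{-2}\leq\lambda\leq t$. Use \eqref{Zg} for lower frequencies and \eqref{crude} for higher ones. This proves \eqref{mixed}.

For $j\leq2$, the first bound in \eqref{mj} follows from Lemma~\ref{lem:N}, \eqref{mixed} and \eqref{interp}. For $3\leq j\leq10$, apply \eqref{interp} to $\Gamma^2g$ with $\eta=\psi t^{-\kappa/10}$, and use \eqref{crude} at order $n-6$. The second bound then follows from \eqref{Sob}. Finally, \eqref{smallslice} is \eqref{interp} on one slice with $\eta=t^{-\kappa/5}$ and $i=n-7$.
\end{proof}

By \eqref{tail}, the values of $g$ outside $\mathcal C$ contribute $O(t^{-10})$ to all the low order quantities below. We call these contributions \emph{negligible} and do not always display them.

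\subsection{Upper bounds for $B$ and its derivatives}

\begin{lemma}\label{lem:B}
Let $\K_{\rm near}$ be the part of $\K$ with $|z|\leq t^{-20}$. Its kernel has $L^1_{w,u}$ norm $O(t^{-38})$. For any Schwartz function $h$,
\begin{gather}
\K h\ls J*\|h\|_1+\K_{\rm near}h+t^{-20}\|h\|_{L^1_{w,u}},\label{K}\\
|B[\nabla_wh]|\ls\|\nabla_wh\|_1+t^{-1}\K\rd_uh.\label{Hardy}
\end{gather}
Consequently
\begin{gather}
\K g\ls b,\qquad\K Zg\ls(Lt^\sigma b)^{\frac12},\qquad\K Z^2g\ls Lt^\sigma,\qquad\K\Gamma^jg\ls Lt^\kappa\mathfrak m_j\quad(j\leq8),\label{Kg}\\
|\nabla_wB|\ls\|\nabla_wg\|_1+t^{-1}(Lt^\sigma b)^{\frac12},\qquad|\nabla_w^3B|\ls\|\nabla_w^3g\|_1+t^{-\frac32+2\sigma}\psi^{-1},\label{dB}\\
|\Gamma^2B|\ls\|\nabla_w^2g\|_1+t^{-1-\sigma/3}.\label{d2B}
\end{gather}
\end{lemma}
\begin{proof}
For $|z|\geq t^{-20}$ and $|z_3|\leq t^{20}$ we have $|z|^{-1}\ls J(z_3)$. This gives \eqref{K}.

For \eqref{Hardy}, move the derivative onto the kernel, which becomes $O(t^{-1}|z|^{-2})$. Then write $h(w_*,u_*)=h(w_*,u)+\int_u^{u_*}\rd_uh$. For the first term, $\int t^{-1}|z|^{-2}\ud u_*=\pi/|w-w_*|$ and Hardy's inequality applies. For the second, use Fubini's theorem and $\int_{|s|\geq|z_3|}(|z'|^2+s^2)^{-1}\ud s\ls|z|^{-1}$.

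The bounds \eqref{Kg} follow from \eqref{K} and Lemmas~\ref{lem:N} and \ref{lem:interp}, using $J*\sqrt N\ls\sqrt{Lb}$. In the same way $\K Z\nabla_wg\ls L^2t^{(\sigma-1)/2}$. Inserting these bounds in \eqref{Hardy} gives \eqref{dB} and \eqref{d2B}.
\end{proof}

The point of \eqref{Hardy} is that its main term has no factor $L$.

\subsection{The equation on a slice}

With $i$ summed over $1,2$, put
\begin{align*}
R&=-t^{-2}w\cdot\nabla_yg+2t^{-1}B_{3i}\,\rd_u\rd_{w_i}g+t^{-2}B_{33}\,\rd_u^2g,\\
R'&=2t^{-1}\rd_uB_{3i}\,\rd_{w_i}g-t^{-2}(\rd_u^2B_{33})\,g .
\end{align*}
The two identities in \eqref{eq:g} and integration by parts give
\begin{equation}\label{eq:slice}
\rd_tg=B':\nabla_w^2g+8\pi g^2+R,\qquad\rd_tN=\int(R+R')\ud w .
\end{equation}

\begin{lemma}\label{lem:R}
On every slice, $\|R\|_1+\|R'\|_1\leq t^{-5/4}(b+t^{-1})$, and $\|\Gamma^jR\|_1+\|\Gamma^jR'\|_1\leq t^{-2-20\sigma}$ for $j=2,3$.
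\end{lemma}
\begin{proof}
In the core $|w|\leq t^\kappa r$. By \eqref{Zg}, \eqref{mixed}, \eqref{Kg} and $\|\nabla_wg\|_1\ls(b/t)^{1/2}$, the five terms of $R$ and $R'$ have $L^1_w$ norms bounded by constant multiples of
\[
t^{\kappa-2}r(t^\sigma b)^{\frac12},\qquad Lt^{(\sigma-3)/2}b,\qquad t^{\sigma-2}b,\qquad L^{\frac12}t^{(\sigma-3)/2}b,\qquad Lt^{\sigma-2}b .
\]
This proves the first claim.

For the second we need a cancellation. Since $a_{3i}=\rd_{z_3}(z_i/|z|)$, we have $B_{3i}=\iint(z_i/|z|)\,\rd_ug\ud w_*\ud u_*$. In the core $|w|\leq W:=t^\kappa(t\beta)^{1/2}$. Up to negligible terms, it follows that $|\Gamma^kB_{3i}|\ls t^{-1}W\mu\,\K\Gamma^{k+1}g$ there. By \eqref{mj} and \eqref{Kg},
\[
\|\Gamma^jR\|_1+\|\Gamma^jR'\|_1\leq t^{3\kappa-2}\Big(\mu W\mathfrak m_{j+1}+\mu^2\max_{0\leq k\leq j+2}\mathfrak m_k\mathfrak m_{j+2-k}+\mu^2W\max_{1\leq k\leq j+2}\mathfrak m_k\mathfrak m_{j+3-k}\Big).
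\]
The sequence $\mathfrak m_k$ is log-convex, so the two maxima are $\mathfrak m_0\mathfrak m_{j+2}$ and $\mathfrak m_1\mathfrak m_{j+2}$. As $\beta\psi^{-2}=t^{-\delta/2}$, the bracket is at most $t^{\kappa+\sigma-\delta/4}+2t^{\kappa+2\sigma-\delta/2}$. Since $\delta=100\sigma$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:N}
We have
\begin{equation}\label{dtN}
|\rd_tN|\leq t^{-\frac54}(b+t^{-1}),\qquad|\rd_tZ^2N|\leq t^{-1-\sigma},
\end{equation}
and $|\rd_tN|\leq(t\jb y\jb u)^{-10}$ if $|y|+|u|>t^\kappa$. Consequently \eqref{B1} is improved, $|Z^2N|\leq1$, and
\begin{equation}\label{dtb}
|\rd_tb|\ls b/t+t^{-11/5},\qquad\rd_t(r^2)\geq-t^{-6/5}r^2 .
\end{equation}
\end{proposition}
\begin{proof}
The bounds for $\rd_tN$ and $\rd_tZ^2N$ follow from \eqref{eq:slice}, Lemma~\ref{lem:R} and \eqref{tail}. They imply $|\rd_tN|\leq t^{-6/5}\jb\zeta^{-4}$. Integrate in time and use \eqref{initial}. For \eqref{dtb}, differentiate the definition of $b$ and use \eqref{J} and \eqref{dtN}.
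\end{proof}

\subsection{The large logarithm}

The next proposition shows that $B'$ is close to a multiple of the identity, and that its $Z$-derivatives are smaller than in \eqref{Kg} by the factor $\kappa$.

\begin{proposition}\label{prop:log}
Consider a slice with $b\geq t^{-1-4\kappa}$. Let $s_0=t^{2\kappa-1}r$ and $b_0=\int_{|s|\geq s_0}N(y,u+s)|s|^{-1}\ud s$. Then $b\ls b_0\ls b$. On the disc $|w|\leq2t^\kappa r$,
\begin{equation}\label{log1}
|B'-b_0I|\ls\kappa b,\qquad|ZB'|\ls\kappa(Lt^\sigma b)^{\frac12}.
\end{equation}
For any function $\phi(w)$ supported in this disc,
\begin{equation}\label{log2}
\|\phi\,Z^2B'\|_1\ls\kappa Lt^\sigma\big(\|\phi\|_1+(tb)^{\frac12}\|\phi\|_2\big).
\end{equation}
\end{proposition}
\begin{proof}
We have $r\leq2t^{2\kappa}(tb)^{1/2}$ and $s_0\leq2t^{4\kappa-1/2}b^{1/2}$. In particular $b(y,u+s)$ is comparable to $b$ for $|s|\leq s_0$.

\pfstep{Step 1: The size of $b_0$} Clearly $b_0\ls b$. By \eqref{Zg}, $b\leq t^{-3/2}+b_0+CL(N+t^\sigma s_0^2)$, and hence $b\ls b_0+LN$. If $N\leq b/L^2$, the last term can be absorbed. Otherwise $\ell\geq t^{1/4}s_0$, and \eqref{ell} gives $b_0\gtrsim LN$.

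\pfstep{Step 2: The far part} Let $h$ be $g$, $Zg$ or $Z^2g$. Write $u_*=u+s$, and let $\K^0$ be the part of $\K$ with $|s|\leq s_0$. If $|s|\geq s_0$ and $(y,w_*,u_*)\in\mathcal C$, then $|w_*|\leq t^\kappa(r+\mu|s|)$, so $|z'|\leq4t^{-\kappa}|s|$. The upper left block of $a(z)$ is then $|s|^{-1}(I+O(t^{-\kappa}))$. Hence
\begin{equation}\label{split}
B'[h]=I\int_{|s|\geq s_0}\Big(\int h(y,w_*,u+s)\ud w_*\Big)\frac{\ud s}{|s|}+O\big(t^{-\kappa}\K h+\K^0h+t^{-10}\big).
\end{equation}
The first term equals $b_0I$ for $h=g$. By Proposition~\ref{prop:N}, $|Z^2N|\leq1$, and so $|ZN|\ls\sqrt N$. The first term is therefore $O(\sqrt{Lb})$ for $h=Zg$ and $O(L)$ for $h=Z^2g$. These terms, and the term $t^{-\kappa}\K h$, satisfy the claimed bounds.

\pfstep{Step 3: The near part} Let $\eta=t^{-5\kappa}r\leq2t^{-3\kappa}(tb)^{1/2}$, so that $\log(ts_0/\eta)=7\kappa L$. A direct computation gives
\[
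\int_{|s|\leq s_0}\Big(\big\||z|^{-1}\big\|_{L^\infty(|w-w_*|\geq\eta)}+\eta^{-1}\big\||z|^{-1}\big\|_{L^2(|w-w_*|\leq\eta)}\Big)\ud s\ls\kappa L .
\]
Indeed, the first norm is $\ls(|s|+\eta/t)^{-1}$, and the second is $t\big(\pi\log(1+\eta^2/t^2s^2)\big)^{1/2}$. With suprema over the slices $|s|\leq s_0$, we obtain
\[
\K^0h\ls\kappa L\sup(\|h\|_1+\eta\|h\|_2),\qquad\|\phi\,\K^0h\|_1\ls\kappa L\,(\|\phi\|_1+\eta\|\phi\|_2)\sup\|h\|_1 .
\]
The second bound gives \eqref{log2}. By \eqref{Sob}, \eqref{interp}, Lemma~\ref{lem:N} and \eqref{mixed},
\[
\|g\|_1+\eta\|g\|_2\ls b/L,\qquad\|Zg\|_1+\eta\|Zg\|_2\ls(t^\sigma b/L)^{\frac12}.
\]
The first bound therefore gives \eqref{log1}.
\end{proof}

In the energy estimates we need a lower bound for the full matrix $B$.

\begin{lemma}\label{lem:elliptic}
Suppose $N(y,u_0)\geq t^{-2}$, and put $d_0=|u-u_0|+t^{-1}(|w|+t^\kappa r(y,u_0))$. For all $\xi=(\xi',\xi_3)\in\R^3$,
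\[
B(y,w,u)\xi\cdot\xi\gtrsim|\xi'|^2N(y,u_0)\int_0^{\ell(y,u_0)}\frac{s^2\ud s}{(s+d_0)^3}.
\]
\end{lemma}
\begin{proof}
We have $a(z)\xi\cdot\xi=|\xi\times z|^2|z|^{-3}\geq|z_3\xi'-\xi_3z'|^2|z|^{-3}$. Consider the two points $(w_*,u_0\pm s)$ with $0\leq s\leq\ell$ and $|w_*|\leq t^\kappa r(y,u_0)$. At both, $|z|\leq s+d_0$. The two vectors $z_3\xi'-\xi_3z'$ differ by $2s\xi'$, so the sum of their squared lengths is at least $2s^2|\xi'|^2$. By \eqref{ell} and \eqref{tail}, the integral of $\min_\pm g(y,w_*,u_0\pm s)$ over these $w_*$ is at least $N(y,u_0)/4$.
\end{proof}

\section{The maximum principle and the localization of $g$}\label{sec:MP}

\begin{proposition}\label{prop:MP}
We have $g\leq C_nt^{1/2}\,\Xi^{-m}$. This improves \eqref{B2}.
\end{proposition}
\begin{proof}
Let $\mathcal L=\rd_t+t^{-2}w\cdot\nabla_y-B:\D^2-8\pi g$, so that $\mathcal Lg=0$. The transport part annihilates $w$ and $v=(y+w/t,u)$, and $|\D v|\ls1/t$. By \eqref{Sob} and \eqref{B3}, $8\pi g\leq1/(4t)$. We compare $g$ with two barriers. Both exceed $g$ at $t=t_*$, by \eqref{initial}. Both also exceed $g$ near infinity, since $g$ is a Schwartz function.

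\pfstep{Step 1} Let $\Psi_1=t^{1/2}\jb v^{-12m}\jb{t^{-3/5}w}^{-12m}$. Since $|B|\ls L$, we have $\mathcal L\Psi_1\geq(\frac1{4t}-C_nLt^{-6/5})\Psi_1>0$. Hence $g\leq\Psi_1$. This proves the claim for $|w|\geq t^{9/10}$, where $t^{-3/5}|w|\geq|w|^{1/3}$.

\pfstep{Step 2} In the region $|w|\leq t^{9/10}$, let $\tilde r$ be the function $r$ evaluated at $\zeta=v$, and put
\[
\Omega=1+\frac{|w|^2}{t^\kappa\tilde r^2},\qquad\Psi_2=t^{\frac12}\jb v^{-12m}\Omega^{-2m}.
\]
On the boundary $|w|=t^{9/10}$ we have $\Psi_2\geq\Psi_1\geq g$. By \eqref{dtb}, the derivative of $\log\Omega$ along the transport flow is at most $t^{-6/5}$. By \eqref{b}, $|r-\tilde r|\leq\mu|w|/t$. Hence
\[
|B|\ls\frac{\tilde r^2}t+t^{2\sigma-2}|w|^2,\qquad|\D\log\Omega|^2+|\D^2\log\Omega|\ls\frac1{t^\kappa\tilde r^2+|w|^2}+\frac{t^{2\sigma-1}}{\tilde r^2}.
\]
The product of these two bounds is $O(t^{-1-\kappa})$ in our region. Thus $\mathcal L\Psi_2>0$ and $g\leq\Psi_2$. To conclude, note that with $X=1+|w|/(t^{\kappa/2}r)\leq t$ we have $\Omega^{1/2}\gtrsim\min\{X,t^{1/4}\}\geq X^{1/4}$.
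\end{proof}

\section{The $L^1_w$ estimates}\label{sec:slice}

\subsection{Smoothing in $w$}

\begin{proposition}\label{prop:smooth}
On a slice with $b\geq t^{-1-3\kappa}$,
\begin{equation}\label{smooth}
\|\nabla_w^jg\|_1\ls\frac bL(tb)^{-\frac j2}\quad(j\leq4),\qquad\|P_\lambda g\|_1\ls\frac bL\big(\lambda\sqrt{tb}\big)^{-4-\sigma}.
\end{equation}
On every slice,
\begin{equation}\label{sharp}
\|g\|_\infty+\|\Gamma^2g\|_1+\|\Gamma^2B\|_\infty\ls\frac1{tL}.
\end{equation}
This improves \eqref{B3}.
\end{proposition}
\begin{proof}
Fix a time $t_0$ and a slice with $\bar b:=b(t_0)\geq t_0^{-1-3\kappa}$. By \eqref{initial}, $t_0\geq2t_*$. By \eqref{dtb}, $b$ is comparable to $\bar b$ on $[t_0/2,t_0]$. So Proposition~\ref{prop:log} applies on this interval. Put
\[
\tau=t/t_0,\qquad\xi=w/(t_0\bar b)^{\frac12},\qquad G(\tau,\xi)=(t_0\log t_0)\,g .
\]
In this proof norms of $G$ are taken in $\xi$. By \eqref{b} and \eqref{B3}, $\|G\|_1\ls1$ and $\|G\|_\infty\ls\|\nabla^2G\|_1\ls L^{1/2}$. We use the Besov norms $\|G\|_{(s)}=\|G\|_1+\sup_{\lambda\geq1}\lambda^s\|P_\lambda G\|_1$.

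Let $\chi$ be a smooth cutoff, equal to $1$ for $|w|\leq t^\kappa r$ and to $0$ for $|w|\geq\frac32t^\kappa r$. Equation \eqref{eq:slice} becomes
\[
\rd_\tau G-\frac{b_0}{\bar b}\Delta G=F:=\tilde B:\nabla^2G+\frac{8\pi}{\log t_0}G^2+\tilde R,\qquad\tilde B=\chi\,\frac{B'-b_0I}{\bar b},
\]
where $\tilde R$ is $t_0^2(\log t_0)R$ plus a negligible term. Lemma~\ref{lem:R} gives $\|\tilde R\|_1\leq1$, $\|\nabla^2\tilde R\|_1\leq t^{-19\sigma}$ and $\|\nabla^3\tilde R\|_1\leq t$. Hence $\|\tilde R\|_{(2+\sigma)}\ls1$.

By \eqref{dB} and \eqref{psi}, $|\nabla_\xi^3B|/\bar b\ls L^{-1}\|\nabla^3G\|_1+t^{2\sigma-\delta/4}$. Together with \eqref{log1} and interpolation on unit squares, this gives
\[
\|\tilde B\|_\infty\ls\kappa,\qquad\|\tilde B\|_{C^3}\ls\kappa+L^{-1}\|G\|_{(4+\sigma)}.
\]
The paraproduct decomposition \cite[Chapter~2]{BCD} gives
\[
\|\phi h\|_{(2+\sigma)}\ls\|\phi\|_\infty\|h\|_{(2+\sigma)}+\|\phi\|_{C^3}\|h\|_1,\qquad\|h^2\|_{(2+\sigma)}\ls\|h\|_\infty\|h\|_{(2+\sigma)}.
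\]
It follows that $\|F\|_{(2+\sigma)}\ls1+(\kappa+L^{-1/2})\|G\|_{(4+\sigma)}$.

The coefficient $b_0/\bar b$ depends only on $\tau$ and is comparable to $1$. Also $\|P_\lambda e^{s\Delta}h\|_1\ls e^{-cs\lambda^2}\|P_\lambda h\|_1$. Duhamel's formula, started at the midpoint $\tau'$ of $[\frac12,\tau]$, therefore yields
\[
\|G(\tau)\|_{(4+\sigma)}\ls(\tau-\tfrac12)^{-3}+\sup_{[\tau',\tau]}\|F\|_{(2+\sigma)}.
\]
So the finite number $X=\sup_{\frac12\leq\tau\leq1}(\tau-\frac12)^3\|G(\tau)\|_{(4+\sigma)}$ satisfies $X\ls1+(\kappa+L^{-1/2})X$. For small $\kappa$ we get $\|G(1)\|_{(4+\sigma)}\ls1$, which is \eqref{smooth}.

On the remaining slices, $\|\nabla_w^2g\|_1\leq t^{-1-\kappa}$ by \eqref{smallslice}. Now \eqref{sharp} follows from \eqref{Sob}, \eqref{mixed} and \eqref{d2B}.
\end{proof}

\subsection{The descent estimate}

\begin{proposition}\label{prop:Z2}
If $\kappa$ is small enough, then $[Z^2g]\leq\frac12t^\sigma$. This improves \eqref{B4}.
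\end{proposition}
\begin{proof}
Let $h$ be a component of $Z^2g$. Differentiate \eqref{eq:slice} twice, multiply by $\operatorname{sgn}h$ and integrate over the slice. Since $B'\geq0$, we have $\int\operatorname{sgn}h\;B':\nabla_w^2h\leq\int|h|\,\rd_{w_i}\rd_{w_j}B'_{ij}$. By \eqref{sharp} and Lemma~\ref{lem:R},
\[
\frac{\ud}{\ud t}\|h\|_1\ls\frac{t^\sigma}{tL}+\big\||Z^2B'||\nabla_w^2g|\big\|_1+\big\||ZB'||\nabla_w^2Zg|\big\|_1+\|Zg\|_1\|\nabla_w^2Zg\|_1 .
\]
The last term bounds $\|Zg\|_2^2$, by \eqref{Sob} and \eqref{interp}. We claim that the right-hand side is $O(\kappa t^{\sigma-1})$.

\pfstep{Case 1: $b\leq t^{-1-2\kappa}$} By \eqref{smallslice}, $\|\nabla_w^2g\|_1\ls t^{\kappa/2}b$ and $\|\nabla_w^2Zg\|_1\ls t^{\kappa/2}(t^\sigma b)^{1/2}$. By \eqref{Kg}, the last three terms are $O(t^{\sigma-1-\kappa})$.

\pfstep{Case 2: $b>t^{-1-2\kappa}$} The bound \eqref{smooth} holds, with comparable $b$, on all slices within distance $c(b/Lt^\sigma)^{1/2}$. For $\lambda\sqrt{tb}\geq1$, interpolate in $\zeta$ between \eqref{smooth} and \eqref{B4}, at the scale $c(b/Lt^\sigma)^{1/2}(\lambda\sqrt{tb})^{-2-\sigma/2}$. This gives
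\[
\|P_\lambda Zg\|_1\ls(t^\sigma b/L)^{\frac12}\big(\lambda\sqrt{tb}\big)^{-2-\sigma/2}.
\]
Summing in $\lambda$, and using \eqref{Zg} for the lower frequencies, we find $\|\nabla_w^2Zg\|_1\ls(t^\sigma b/L)^{1/2}(tb)^{-1}$. By \eqref{log1}, the third term is $O(\kappa t^{\sigma-1})$. The fourth is $O(t^{\sigma-1}/L)$. For the second we use \eqref{log2}, noting that $\|\nabla_w^2g\|_1+(tb)^{1/2}\|\nabla_w^2g\|_2\ls(tL)^{-1}$ by \eqref{Sob} and \eqref{smooth}.

This proves the claim. Integration in time gives $[Z^2g]\leq t_*^{-1}+C\kappa\sigma^{-1}t^\sigma$. We now fix $\kappa$ so small that $C\kappa\sigma^{-1}\leq\frac14$.
\end{proof}

\section{Energy estimates}\label{sec:EE}

Fix $T\in[t_*,T_{Boot})$. Let $p=1+1/\log T$, and let $p'$ be the dual exponent. We work on $[t_*,T]$, where $t^{1/p'}\leq e$. Define
\begin{gather*}
\omega=\big(\psi^2+t^{-6/5}|w|^2+t^{-4\kappa}u^2\big)^{\frac12},\qquad H=(\Gamma^\alpha g)_{|\alpha|=n},\qquad\Theta=|H|,\\
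E=\|\omega^n\Theta\|_{L^p},\qquad\E=E+1,\qquad d=\sum_{|\alpha|=n}B\,\D H_\alpha\cdot\D H_\alpha,\qquad\mathfrak D=\int\omega^{np}\Theta^{p-2}d .
\end{gather*}

\subsection{Preliminary estimates}

The weight $\omega^n$ changes by at most a factor $2$ on cubes of side $t^{1/4}$. On the box $\mathcal B=\{|w|\leq t^{11/20},\ |u|\leq t^\kappa\}$, which contains $\mathcal C$, we have $\omega^n\leq2\psi^n$.

Since $\|\omega^ng\|_{L^p}\leq t^{\delta n}$, inequality \eqref{interp} on cubes of side $t^\delta$ gives the first bound below. The second follows from \eqref{interp} on cubes of side $t^{-4n}$, together with \eqref{B2}:
\begin{equation}\label{lower}
\|\omega^n\Gamma^jg\|_{L^p}\leq C_nt^{\delta(n-j)}\E\quad(j\leq n),\qquad\|\omega^n\Gamma^jg\|_{L^p(\mathcal C^c)}\leq t^{-3n}\E\quad(j\leq n-1).
\end{equation}
By H\"older's inequality and $t^{1/p'}\leq e$,
\begin{equation}\label{Holder}
\psi^n\|h\|_1\ls\|\omega^nh\|_p,\qquad\psi^n\|h\|_{L^1_{w,u}}\ls\|\omega^nh\|_{L^p_{w,u}}.
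\end{equation}
Similarly, \eqref{sharp}, \eqref{B4} and $\|\Gamma^2g\|_\infty\leq1$ give
\begin{equation}\label{base}
\|\Gamma^2g\|_p\ls(tL)^{-1},\qquad\|\mu^{-2}Z^2g\|_p\ls t^{-1-\sigma}.
\end{equation}

\subsection{Controlling the commutators}

The dissipation $\mathfrak D$ comes with the small factor $p-1$. For the commutators with one derivative on $B$ we therefore need one more logarithm than Ole\u\i nik's inequality provides.

\begin{lemma}\label{lem:first}
Let $\rd$ be a component of $\Gamma$, and let $S=\D^2\Gamma^\alpha g$ with $|\alpha|=n-1$. Then $(\rd B:S)^2\ls d/(tL^2)$.
\end{lemma}
\begin{proof}
The columns of $S$ satisfy
\begin{equation}\label{columns}
BSe_j\cdot Se_j\leq d\quad(j=1,2),\qquad BSe_3\cdot Se_3\leq(\mu/t)^2d .
\end{equation}
So $\operatorname{tr}(SBS)\leq3d$. If $\rd$ is a component of $\mu^{-1}Z$, then $|\rd^2B|\ls Lt^{-1-\sigma}$, and Lemma~\ref{lem:GO}(ii) gives the claim. Now let $\rd$ be a derivative in $w$.

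\pfstep{Case 1: $b\leq t^{-1-2\kappa}$ or $N\leq t^{-2\kappa}b$} Here $\|\nabla_w^2g\|_1\ls t^{-1-\kappa}$. This follows from \eqref{smallslice} if $b\leq t^{-1-2\kappa}$, and otherwise from \eqref{smooth} and $\|\nabla_w^2g\|_1^2\ls N\|\nabla_w^4g\|_1$. By \eqref{d2B}, $|\rd^2B|\ls t^{-1-\kappa}$ on the whole slice. Lemma~\ref{lem:GO}(ii) again suffices.

\pfstep{Case 2: $|w|\geq t^{1/4}r$} We estimate $\rd^2B$ at points within distance $|w|/2$ of $w$. Split the kernel with a smooth cutoff at $|z|\sim|w|/(100t)$. On the outer part we differentiate the kernel, which gives $C|w|^{-2}\K g$. On the inner part we differentiate $g$. There $|w_*|\geq|w|/4$ and $r(y,u_*)\leq r+\mu|w|/t\leq2t^{-1/4}|w|$. So the inner part lies outside $\mathcal C$ and is negligible. Thus $|\rd^2B|+|w|^{-2}|B|\ls t^{-3/2}$. Apply Lemma~\ref{lem:GO}(ii) with $\eta=|w|/2$.

\pfstep{Case 3: All other points} Apply Lemma~\ref{lem:elliptic} with $u_0=u$. Since $\ell\geq t^{1/5}d_0$, we get $B\xi\cdot\xi\gtrsim NL|\xi'|^2$. By \eqref{dB}, \eqref{interp} and \eqref{sharp}, $|\rd B|^2\ls N/(tL)$.

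Write $S=S'+S''$, where $S'$ is the upper left $2\times2$ block. By \eqref{columns}, $|S'|^2\ls d/(NL)$, and so $(\rd B:S')^2\ls d/(tL^2)$. By symmetry of $S$, \eqref{columns} also gives $S_{3j}^2\ls(\mu/t)^2d/(NL)$ for $j=1,2$. Hence
\[
\operatorname{tr}(S''BS'')=BSe_3\cdot Se_3+B_{33}(S_{31}^2+S_{32}^2)\leq t^{-\frac12}d .
\]
Lemma~\ref{lem:GO}(ii) and \eqref{sharp} now give $(\rd B:S'')^2\ls t^{-3/2}d$.
\end{proof}

\begin{lemma}\label{lem:products}
Let $3\leq k\leq n-1$ and $j=n+2-k$. Then
\begin{gather}
\big\|\omega^n\|\Gamma^kg\|_1\,\Gamma^jg\big\|_{L^p}\leq\frac{C_n}{tL}\E,\label{P1}\\
\Big\|\omega^n\,\K\Big(\frac\mu t|\Gamma^kg|+\mu^{-k}|Z^kg|\Big)\,\Gamma^jg\Big\|_{L^p}\leq\frac{\log T}{tL^2}\E.\label{P2}
\end{gather}
Moreover, with an absolute constant,
\begin{equation}\label{P3}
\|\omega^n(\K\Theta)\,\Gamma^2g\|_{L^p}\ls\E/t .
\end{equation}
\end{lemma}
\begin{proof}
\pfstep{Step 1: Reduction to $\mathcal B$} Let $\|h\|_*=\sup\jb w^3\jb u^2|h|$. Splitting $\K$ at $|z|=1$ and using \eqref{Holder}, we get
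\[
\big\|\omega^n(\|h\|_1+\K h)\phi\big\|_{L^p}\ls t^2\min\big\{\|h\|_*\|\omega^n\phi\|_{L^p},\ \|\omega^nh\|_{L^p}\|\omega^n\phi\|_*\big\}.
\]
In each product one factor has order $i\leq n/2+1$. By \eqref{B5} and \eqref{tail}, $\|\omega^n\Gamma^ig\|_*\leq t^{A+\delta n+3}$ and $\|\mathbf 1_{\mathcal B^c}\omega^n\Gamma^ig\|_*\leq t^{-2n}$. The other factor is bounded by \eqref{lower}. Up to an error $t^{-2}\E$, we may therefore restrict both factors to $\mathcal B$ in \eqref{P1} and \eqref{P2}. In \eqref{P3} we may restrict the factor $\Gamma^2g$ to $\mathcal B$.

\pfstep{Step 2: Proof of \eqref{P3}} Replace $\omega^n$ by $2\psi^n$, which depends only on $(t,y)$, and apply \eqref{K} to $\Theta$. By Young's inequality in $u$, \eqref{J}, \eqref{Holder} and \eqref{base}, the first term of \eqref{K} contributes at most $CL\cdot(tL)^{-1}E$. The other two contribute at most $t^{-2}E$.

\pfstep{Step 3: Proof of \eqref{P1}} Tile the $y$-plane by squares $Q$ of side $t^{-1/4}$. Let $\chi_Q$ equal $1$ on $Q\times\mathcal B$ and be supported in $2Q\times2\mathcal B$, with $|\Gamma^i\chi_Q|\leq C_nt^{-i/4}$. Let $\psi_Q$ be the value of $\psi$ at the center of $Q$, and $e_Q=\|\Gamma^{n-2}(\chi_Q\Gamma^2g)\|_{L^p}$. By the Leibniz rule and \eqref{lower},
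\begin{equation}\label{sumQ}
\sum_Q\psi_Q^{np}e_Q^p\leq C_n\E^p .
\end{equation}
Put $\theta_i=(i-2)/(n-2)$. Lemma~\ref{lem:GN} for $\chi_Q\Gamma^2g$ and \eqref{base} give
\begin{equation}\label{GNQ}
\|\mathbf 1_{Q\times\mathcal B}\Gamma^ig\|_{L^{p/\theta_i}_\zeta L^p_w}\leq C_n(tL)^{\theta_i-1}e_Q^{\theta_i}\qquad(3\leq i\leq n-1).
\end{equation}
On $\mathcal B$ the norm $\|\cdot\|_1$ is bounded by $C\|\cdot\|_p$. Since $\theta_k+\theta_j=1$, H\"older's inequality and \eqref{sumQ} give \eqref{P1}.

\pfstep{Step 4: Proof of \eqref{P2}} The $L^{p'}_{w_*}$ norm of $|z|^{-1}$ is $O(|z_3|^{-1+2/p'})$. Its integral over $|z_3|\leq2t^\kappa$ is $O(\log T)$. So on $\mathcal B$ the operator $\K$ maps $L^q_uL^p_w$ to $L^q_uL^\infty_w$ with norm $O(\log T)$, for every $q$.

Now apply Lemma~\ref{lem:GN} to $\chi_Q\mu^{-2}Z^2g$, with $Z$-derivatives only. By \eqref{base}, $\mu^{-k}Z^kg$ satisfies \eqref{GNQ} with an extra factor $t^{-\sigma/(2n)}$. The same is clearly true of $(\mu/t)\Gamma^kg$. As in Step~3, the left-hand side of \eqref{P2} is at most $C_nt^{-1-\sigma/(2n)}(\log T)\,\E$.
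\end{proof}

\subsection{The main energy estimate}

\begin{proposition}\label{prop:EE}
There is an absolute constant $C_0$ such that $\E(T)\leq2T^{C_0+1}$.
\end{proposition}
\begin{proof}
Let $\nu_\alpha$ be the number of $Z$-derivatives in $\Gamma^\alpha$. By \eqref{eq:g},
\begin{gather*}
\big(\rd_t+t^{-2}w\cdot\nabla_y-B:\D^2\big)H_\alpha+(\tfrac12+\sigma)\frac{\nu_\alpha}tH_\alpha=F_\alpha,\\
F_\alpha=\sum_{0<\alpha'\leq\alpha}\binom\alpha{\alpha'}B[\Gamma^{\alpha'}g]:\D^2\Gamma^{\alpha-\alpha'}g+8\pi\Gamma^\alpha(g^2)+O(nt^{-2}\mu\Theta).
\end{gather*}
Write $H=(H^Z,H^w)$, where $H^Z$ consists of the components with $\nu_\alpha=n$. Since $B\D\Theta\cdot\D\Theta\leq d$,
\[
\Theta^{p-2}H\cdot(B:\D^2H)\leq\tfrac1pB:\D^2\Theta^p-(p-1)\Theta^{p-2}d .
\]
Multiply the equation by $\omega^{np}\Theta^{p-2}H_\alpha$, sum over $\alpha$ and integrate. (Near the zeros of $\Theta$, one first replaces $\Theta$ by $(\Theta^2+\eta)^{1/2}$ and lets $\eta\to0$.) With $\dot\omega=(\rd_t+t^{-2}w\cdot\nabla_y)\omega$, we obtain $\frac1p\frac{\ud}{\ud t}E^p+(p-1)\mathfrak D\leq I+II+III$, where
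\begin{gather*}
I=\frac1p\int\Theta^p\,\D_i\D_j(B_{ij}\omega^{np}),\qquad II=n\int\omega^{np}\Theta^{p-2}\Big(\frac{\dot\omega}\omega\Theta^2-\frac{|H^Z|^2}{2t}\Big),\qquad III=\int\omega^{np}\Theta^{p-1}|F| .
\end{gather*}

\pfstep{Step 1: The term $I$} We have $\D_i\D_jB_{ij}\leq0$, $|B|\ls L$ and $|\D B|\ls t^{-1/2}$. Also $|\D^i\omega|\ls t^{-3i/5}$ for $i=1,2$. Hence $I\leq C_nt^{-11/10}E^p$.

\pfstep{Step 2: The term $II$} By \eqref{psi} and Proposition~\ref{prop:N},
\[
\frac{\dot\omega}\omega\leq\frac\delta{2t}\,\frac{t^\delta\rho}{\omega^2}+t^{-6/5}.
\]
On $H^Z$ the first term is dominated by the negative term in $II$. Outside the set $\mathcal G=\{\omega^2\leq nt^\delta\rho\}$ it is at most $1/(nt)$. Therefore
\[
II\leq\frac2tE^p+\frac ntE^{p-1}\|\omega^nH^w\|_{L^p(\mathcal G)}.
\]
The set $\mathcal G$ lies in $\mathcal G'=\{\rho\geq t^{-\delta}/n,\ |w|\leq t^{7/10},\ |u|\leq t^\delta\}$, and so do its translates in $w$ by $O(t^{1/4})$. If $\rho(y)\geq t^{-\delta}/n$, there is $|u_0|\leq t^\kappa$ with $N(y,u_0)\geq t^{-\delta-2\kappa}$. Lemma~\ref{lem:elliptic}, with $d_0\leq3t^\delta$, then gives $|\nabla_wH|^2\leq t^{6\delta}d$ on $\mathcal G'$.

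Each component of $H^w$ is a $w$-derivative of a component of $\Gamma^{n-1}g$. Apply \eqref{interp} on squares of side $t^{1/4}$ in each slice, and then use H\"older's inequality and \eqref{lower}:
\begin{align*}
\|\omega^nH^w\|_{L^p(\mathcal G)}&\leq C_n\big(t^{\frac14}\|\omega^n\nabla_wH\|_{L^p(\mathcal G')}+t^{-\frac14}\|\omega^n\Gamma^{n-1}g\|_{L^p}\big)\\
&\leq C_n\big(t^{\frac14+3\delta}\,\mathfrak D^{\frac12}E^{1-\frac p2}+t^{\delta-\frac14}\E\big).
\end{align*}
By Young's inequality, $II\leq\frac{p-1}2\mathfrak D+(3t^{-1}+t^{-5/4}\log T)E^{p-1}\E$.

\pfstep{Step 3: The term $III$} Note that $|\D^2h|\ls|\Gamma^2h|$. We go through the terms of $F_\alpha$.
\begin{itemize}
\item For $|\alpha'|=1$, Lemma~\ref{lem:first} and Young's inequality give the bound $\frac{p-1}2\mathfrak D+C_n\frac{\log T}{tL^2}E^p$.
\item For $|\alpha'|=2$, \eqref{sharp} gives $\frac{C_n}{tL}E^p$. The same bound holds for $16\pi gH_\alpha$ and for $O(nt^{-2}\mu\Theta)$.
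\item For $3\leq|\alpha'|=k\leq n-1$, we use \eqref{Hardy} if $\Gamma^{\alpha'}$ contains a $w$-derivative. In all cases
\[
|B[\Gamma^{\alpha'}g]|\ls\|\Gamma^kg\|_1+\K\big(\tfrac\mu t|\Gamma^kg|+\mu^{-k}|Z^kg|\big),
\]
so \eqref{P1} and \eqref{P2} apply.
\item The remaining terms of $\Gamma^\alpha(g^2)$ have the form $\Gamma^ig\,\Gamma^{n-i}g$ with $1\leq i\leq n/2$. By \eqref{Sob}, $|\Gamma^ig|\leq C_n\|\Gamma^{i+2}g\|_1$, so \eqref{P1} applies.
\item For $\alpha'=\alpha$ the binomial coefficient is $1$. The Euclidean norm in $\alpha$ of these terms is at most $C(\K\Theta)|\Gamma^2g|$. By \eqref{P3} they contribute $Ct^{-1}E^{p-1}\E$, with $C$ absolute.
\end{itemize}

\pfstep{Step 4: Conclusion} Since $L\leq\log T$, we have shown that
\[
\frac{\ud}{\ud t}\E\leq\Big(\frac{C_0}t+\frac{C_n\log T}{tL^2}\Big)\E
\]
with $C_0$ absolute. The integral of the second coefficient is at most $C_n\log T/\log t_*\leq\log T$. By \eqref{initial}, $\E(t_*)\leq2$. Gr\"onwall's inequality finishes the proof.
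\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BA}]
The assumptions \eqref{B1}--\eqref{B4} were improved in Propositions~\ref{prop:N}, \ref{prop:MP}, \ref{prop:smooth} and \ref{prop:Z2}. For \eqref{B5}, apply the embedding $W^{5,1}\subset L^\infty$ and \eqref{interp} on five-dimensional cubes of side $\psi$. At the time $T$, and for $j\leq n-5$, this gives
\[
\psi^j|\Gamma^jg|\leq C_n(\mu^3E+\|g\|_{L^\infty})\leq T^{C_0+3}.
\]
Here $T$ is arbitrary, and $C_0$ does not depend on $A$ or $n$. We take $A=C_0+4$.
\end{proof}

\section{Putting everything together (Proof of Theorem~\ref{thm:main})}\label{sec:everything}

Let $f$ be the maximal solution given by Proposition~\ref{prop:local}. By \eqref{initial}, the assumptions \eqref{B1}--\eqref{B5} hold strictly on $[t_*,2t_*]$. Since $g$ is continuous in time with values in $\mathcal S$, the best constant in each of them is continuous in time. Theorem~\ref{thm:BA} therefore shows that they hold as long as $f$ exists. By \eqref{B5} and \eqref{tail}, $\|f(t)\|_{20,2}$ is bounded on bounded time intervals. Hence $T_{\max}=\infty$.

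The bound $\|f(t)\|_{L^\infty}\ls((2+t)\log(2+t))^{-1}$ follows from \eqref{sharp}. It gives $\|f(t)\|_{L^\infty}\ls\epsilon$ for $t\geq(16\pi\epsilon)^{-1}$. At earlier times the maximum principle gives $\|f(t)\|_{L^\infty}\leq\epsilon(1-8\pi\epsilon t)^{-1}\leq2\epsilon$. Finally, $\int f\ud v=(t+t_*)^{-2}\rho$, and $\rho\leq2$ by \eqref{B1}. \qed

\section{Long-time asymptotics}\label{sec:long}

All the estimates above now hold for every $t\geq t_*$. By Proposition~\ref{prop:N}, $N(t)$ converges in $C^2$ and in $L^1$ to a function $N_\infty\geq0$. Its integral is the conserved mass.

\begin{lemma}\label{lem:moment}
On every slice, $X:=\int|w|^4g\ud w\ls(tL)^2$.
\end{lemma}
\begin{proof}
Multiply \eqref{eq:slice} by $|w|^4$ and integrate by parts. We use $N\leq1$, $|B|\ls L$, $|\nabla_wB|\ls t^{-1/2}$, \eqref{sharp} and Lemma~\ref{lem:R}. This gives
\[
\rd_tX\leq C\big(LX^{\frac12}+t^{-\frac12}X^{\frac34}+(tL)^{-1}X+t\big)\leq t^{-1}X+CtL^2 .
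\]
Integrate in time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotics}]
All limits in Steps 1 and 2 are uniform for $\zeta$ in a compact subset of $\{N_\infty>0\}$, and the constants may depend on this subset. For large $t$, \eqref{b} shows that $b$ is comparable to $L$ there. By \eqref{smooth},
\begin{equation}\label{natural}
\|\nabla_w^jg\|_1\ls(tL)^{-j/2}\qquad(j\leq4).
\end{equation}

\pfstep{Step 1: The coefficient} Fix $\Lambda\geq1$. We claim that $B'=N_\infty LI+o(L)$ uniformly for $|w|\leq\Lambda(tL)^{1/2}$. Let $\eta>0$ be small, and split the integral defining $B'$ at $|z_3|=t^{\eta-1/2}$.

The inner part is $O(\eta L+1)$. To see this, use $N\leq1$ where $|w-w_*|\geq t^{1/2}$, and $g\ls(tL)^{-1}$ where $|w-w_*|\leq t^{1/2}$. In the outer part, the upper left block of $a(z)$ is $|z_3|^{-1}I+O(|z'|^2|z_3|^{-3})$. By Lemma~\ref{lem:moment} the error contributes $O(\Lambda^2Lt^{-2\eta})$. Since $N$ is uniformly Lipschitz and satisfies \eqref{B1}, the main term is $(1-2\eta)LN\,I+O(1)$. Letting $\eta\to0$ proves the claim.

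\pfstep{Step 2: The profile} By Lemma~\ref{lem:moment}, the mass of $g$ in $|w|\geq\frac12\Lambda(tL)^{1/2}$ is $O(\Lambda^{-4})$. Interpolating with \eqref{natural}, we see that $\nabla_w^2g$ has $L^1$ norm $O(\Lambda^{-2}(tL)^{-1})$ in $|w|\geq\Lambda(tL)^{1/2}$. Combine this with Step~1, $|B|\ls L$, \eqref{sharp} and Lemma~\ref{lem:R}. We obtain
\[
\|\rd_tg-N_\infty L\,\Delta_wg\|_1=o(1/t).
\]
For fixed $\eta\in(0,\frac12)$, Duhamel's formula gives $\|g(t)-e^{D\Delta}g(\eta t)\|_1=o(1)$, where $D=N_\infty tL(1-\eta+o(1))$. By Lemma~\ref{lem:moment}, $\int|w|g(\eta t)\ud w\ls(\eta tL)^{1/2}$. So $e^{D\Delta}g(\eta t)$ differs from $N(\eta t)(4\pi D)^{-1}e^{-|w|^2/4D}$ by $O(\sqrt\eta)$ in $L^1_w$. Letting $\eta\to0$, we conclude that
\begin{equation}\label{glimit}
tL\,g\big(t,y,(tL)^{\frac12}\xi,u\big)\to\frac1{4\pi}e^{-|\xi|^2/(4N_\infty)}
\end{equation}
in $L^1_\xi$. The convergence is also uniform in $\xi$, by \eqref{natural}, \eqref{interp} and \eqref{Sob}.

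\pfstep{Step 3: The original variables} Take $x=tv'+\sqrt{t\log t}\,\xi$. Then $f(t,x,v)=g(t+t_*,y,w,v_3)$, with $w=t_*v'-\sqrt{t\log t}\,\xi$ and $y\to v'$. Thus \eqref{glimit} gives \eqref{profile}, locally uniformly on $\R^2\times\{N_\infty>0\}$. The integral of the limit over this set is $\int N_\infty$, which is the total mass. Convergence in $L^1$ follows from Scheff\'e's lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:macro}]
At a fixed point $x$ we have $\mathrm dv=t^{-2}\ud w\ud u$ in the shifted time. The first limit follows from $N\to N_\infty$ and \eqref{B1}.

For the second, consider $(tL)^{-1}\int|w|^2g\ud w$. By Lemma~\ref{lem:moment} it is bounded by $C\sqrt N\leq C\jb u^{-2}$. It therefore tends to $0$ where $N_\infty=0$. Where $N_\infty>0$ it tends to $4N_\infty^2$, by \eqref{glimit} and Lemma~\ref{lem:moment}. Now apply dominated convergence in $u$. The shift of time by $t_*$ changes $x/t$ only by $O(1/t)$, which affects neither limit.
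\end{proof}

\end{document}
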